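# Leapfrogging vortex patches without a Cantor set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hassainia, Hmidi and Masmoudi constructed four Euler vortex patches that leapfrog for all time, for orbit parameters in a Cantor set. We prove their theorem for every orbit parameter and every small core size. The core area is adjusted by a stretched-exponentially small amount, and no adjustment is needed outside a parameter set of measure $e^{-c/\varepsilon^2}$. We also desingularize every nondegenerate relative periodic orbit of the $N$-vortex problem, with arbitrary circulations and no symmetry assumption. All the patches have analytic boundaries.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$ and write $a\cdot b=\operatorname{Re}(\bar ab)$, $a\wedge b=\operatorname{Im}(\bar ab)$ and $\nabla=\partial_1+i\partial_2$. The Euler equation is
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=i\nabla\psi,\qquad \Delta\psi=\omega .$$

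Place point vortices of circulation $\pi$ at $z_{1,2}(0)=\frac i2(y_0\pm\xi_0)$, and vortices of circulation $-\pi$ at the conjugate points. Love [L] showed that they leapfrog when $0<\xi_0<y_0/\sqrt2$. That is, $z_k(t+T)=z_k(t)+L$, with a period $T$ and a real drift $L$ depending on $\xi_0$. One seeks Euler solutions
$$\begin{gathered}\omega=\varepsilon^{-2}\sum_{k=1}^2\big(\mathbf 1_{D_{t,k}}-\mathbf 1_{\overline{D_{t,k}}}\big),\qquad D_{t,k}=z_k(t)+\varepsilon O_{t,k},\\ O_{t+T,1}=O_{t,1},\qquad O_{t,2}=O_{t+T/2,1},\end{gathered}\tag{1}$$
where the bar is complex conjugation and $O_{t,k}$ is close to the unit disc.

### Known results

Hassainia, Hmidi and Masmoudi [HHM, Theorem 1.1] obtained (1) for small $\varepsilon$ and $\xi_0$ in a Cantor-like set $\mathcal C_\varepsilon\subset[\xi_*,\xi^*]$. Their proof bounds the measure of the complement by a small power of $\varepsilon$. Their domains $O_{t,k}$ have area $\pi$ and Sobolev boundaries.

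The method was extended to one vortex in a bounded domain and its reflected copies [HHR], to vortex rings [GHH], and to oscillations of a translating pair [FHM]. Each of these results holds on a parameter set of asymptotically full measure and reduces to the equation of a single contour. General configurations were treated in the case of rigid motion [HW].

### New results

Call $O_t$ *nearly circular* if its boundary has a parametrization $e^{i\theta}+O(\varepsilon^2)$ that is $C^1$ in $t$ and holomorphic in $|\operatorname{Im}\theta|<1$, with the bound uniform on that strip.

**Theorem 1.** *Fix $y_0>0$ and $0<\xi_*<\xi^*<y_0/\sqrt2$. There are $\varepsilon_0,c>0$ such that the following hold for every $\varepsilon\in(0,\varepsilon_0)$.*

*(a) For **every** $\xi_0\in[\xi_*,\xi^*]$ there is a solution (1) with nearly circular domains $O_{t,k}$ of area $\pi+O(\exp(-\varepsilon^{-c}))$.*

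*(b) Outside a set of $\xi_0$ of measure at most $e^{-c/\varepsilon^2}$, the area can be taken to be exactly $\pi$.*

Thus the statement of [HHM, Theorem 1.1], which does not prescribe the area, holds with $\mathcal C_\varepsilon=[\xi_*,\xi^*]$. The vorticity, the period and the drift are all exact. In particular the scale-invariant quantity $T\varepsilon^{-2}$ is prescribed and may be resonant, so (a) does not follow from (b) by rescaling. We do not claim that the area can be exactly $\pi$ for all parameters.

For the general result, let $\Omega$ be the plane, the upper half-plane, or a bounded simply connected domain. Let $G(x,y)\sim\log|x-y|$ be its Green function. Put $G_{kl}=G$ for $k\ne l$ and $G_{kk}=G-\log|x-y|$.

A *Killing function* is a function $\chi=\frac\varpi2|x|^2+(\text{linear})$ such that the flow of $i\nabla\chi$ preserves $\Omega$. Adding $\chi$ to the stream function means passing to a uniformly translating or rotating frame. In that frame, vortices of circulations $2\pi\kappa_k\neq0$ obey
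$$\kappa_k\dot z_k=i\nabla_kH,\qquad H=\sum_k\kappa_k\chi(z_k)+\frac12\sum_{k,l}\kappa_k\kappa_lG_{kl}(z_k,z_l).\tag{2}$$

A *momentum* is a function $\sum\kappa_k\chi'(z_k)$, where $\chi'$ is a Killing function and $\nabla\chi\wedge\nabla\chi'$ is a constant whose product with $\sum\kappa_k$ is zero. Momenta are first integrals of (2).

A $T$-periodic solution of (2) is *nondegenerate* if the $T$-periodic solutions of the linearized system are spanned by the Hamiltonian vector fields of $H$ and of the momenta. These are the solutions forced by symmetry.

**Theorem 2.** *Let $z(t)$ be a nondegenerate $T$-periodic solution of (2), and let $r_1,\dots,r_N>0$. There are $c>0$ and a set $\mathscr E\subset(0,1)$ with $|(0,\varepsilon)\setminus\mathscr E|\le e^{-c/\varepsilon^2}$ for all small $\varepsilon$, with the following property. For $\varepsilon\in\mathscr E$, the Euler equation in the same frame has a $T$-periodic solution*
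$$\omega=\sum_k\frac{2\kappa_k}{\varepsilon^2r_k^2}\,\mathbf 1_{z_k(t)+\varepsilon r_kO_{t,k}}$$
*with nearly circular domains $O_{t,k}$ of area $\pi$.*

Section 7 shows that all of Love's orbits are nondegenerate in the half-plane. Section 9 gives further examples, including leapfrogging with unequal strengths and non-rigid motions of three vortices.

### Method

We solve for a parametrization of the boundary in which fluid particles rotate uniformly, as in the parameterization method of KAM theory [LGJV]. An iteration in the spirit of Neishtadt [N] gives an exponentially accurate approximate solution. Symmetries are handled by unfolding parameters, as in [M]. From [HHM] we take the observation that the small divisors cost only spatial derivatives, which smoothing terms absorb.

Theorem 2 then follows from monotonicity of eigenvalues, a device used for instance in [BB]. Theorem 1(a) uses a different mechanism. The ambient strain slows the boundary particles slightly, and this prevents more than a bounded number of low modes from resonating at once.

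## 2. The equation

Rescale time so that the period is $2\pi$. This multiplies $\kappa_k$ and $\chi$ by $T/2\pi$. Integrals over $\mathbb T=\mathbb R/2\pi\mathbb Z$ are normalized to have mass one, and $\langle\cdot\rangle$ is the time average. Throughout, $\varepsilon$ is small and constants are independent of it.

In Sections 2–6 we consider a family of data $(\kappa,r,\chi,z)$ depending analytically on $\lambda$ in a compact interval $\Lambda$. We assume that the periodic solutions of the linearized system have a basis
$$V_m=\big(i\kappa_k^{-1}\nabla_kH_m(z(t))\big)_k,$$
where each $H_m$ is $H$ or a momentum and is analytic in $\lambda$. Put
$$\varepsilon_k=\varepsilon r_k,\qquad b_k=\kappa_k/r_k^2,\qquad \beta_k=b_k/\varepsilon^2,\qquad Y_{m,k}=r_k^{-1}\nabla_kH_m(z(t)).$$

Let $\Psi_k(t,x)=\chi(x)+\sum_l\kappa_lG_{kl}(x,z_l(t))$, so that $\dot z_k=i\nabla\Psi_k(z_k)$. Since $\Psi_k-\frac\varpi2|x|^2$ is harmonic near $z_k$,
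$$\frac i{\varepsilon_k}\big[\nabla\Psi_k(z_k+\varepsilon_ky)-\nabla\Psi_k(z_k)\big]=i\varpi y+\sum_{n\ge1}\varepsilon^{n-1}\,\overline{s_{k,n}(t)\,y^n}.$$
We write $s_k=s_{k,1}$ for the strain. In the variables $\delta z_k=r_k\zeta_k$, the linearization of (2) is $\dot\zeta=M\zeta$, where
$$(M\zeta)_k=i\varpi\zeta_k+\bar s_k\bar\zeta_k+i\sum_l\frac{r_l}{r_k}\kappa_l\nabla_x(\zeta_l\cdot\nabla_y)G_{kl}(z_k,z_l).\tag{3}$$
Write $\mu Y=\sum_m\mu_mY_m$ and $\mathcal C_m(\zeta)=\sum_k\kappa_kr_k^2\langle Y_{m,k}\wedge\zeta_k\rangle$.

**Lemma 3.** *The operator $(\zeta,\mu)\mapsto(\dot\zeta-M\zeta-\mu Y,\ \mathcal C(\zeta))$ is invertible on periodic functions. Its inverse gains one derivative in every $H^s$. It also does so in the supremum norm on $|\operatorname{Im}t|<\rho$, uniformly for $\rho\le\rho_0$ with some $\rho_0>0$.*

*Proof.* The operator is Fredholm of index zero. Since $H_n$ is a first integral, an element of the kernel satisfies
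$$\frac d{dt}(\nabla H_n\cdot\delta z)=\sum_m\mu_m\nabla H_n\cdot\nabla H_m.$$
The Gram matrix $\langle\nabla H_n\cdot\nabla H_m\rangle$ is invertible, so $\mu=0$. Hence $\delta z$ lies in the span of the $V_m$. As $\mathcal C_m(\zeta)=\sum_k\kappa_k^2\langle V_{m,k}\cdot\delta z_k\rangle=0$, it vanishes. The bounds on strips follow by integrating the ODE in the imaginary direction. ∎

Let $X_\sigma$ be the algebra of continuous functions of $t\in\mathbb T$ with values in the weighted Wiener algebra in $\theta$, with
$$\|f\|_\sigma=\sup_t\sum_j|f_j(t)|e^{\sigma|j|},\qquad \|f\|_{\sigma,1}=\|f\|_\sigma+\|f_\theta\|_\sigma,\qquad 0\le\sigma\le6.$$
"Mode" always refers to $\theta$. Kernels in $(\theta,\theta')$ are measured with the weight $e^{\sigma(|j|+|j'|)}$. When $t$ or $\lambda$ is complex, a function and its conjugate are continued separately.

Let $W_k(t,\theta)$ be close to $e^{i\theta}$ and bound a domain $O_k$. Define
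$$S[W](\theta)=\int_{\mathbb T}\frac{W(\theta')-W(\theta)}{\overline{W(\theta')}-\overline{W(\theta)}}\ \overline{W_\theta(\theta')}\,d\theta',$$
$$\Psi_k^W(x)=\Psi_k(x)+\sum_l\frac{\kappa_l}\pi\int_{O_l}\big[G_{kl}(x,z_l+\varepsilon_ly)-G_{kl}(x,z_l)\big]dy,$$
$$B_k[W]=\frac i{\varepsilon_k}\big[\nabla\Psi_k^W(z_k+\varepsilon_kW_k)-\nabla\Psi_k(z_k)\big].$$
By Stokes' formula, $S[W]$ is the self-induced boundary velocity of a patch of vorticity $2$. We shall solve
$$\mathcal F_k(W,\alpha,\mu):=\partial_tW_k+\alpha_k\partial_\theta W_k-U_k=0,\qquad \mathfrak a_k:=\int_{\mathbb T}W_k\wedge\partial_\theta W_k\,d\theta-1=0,\tag{4}$$
where $U_k=\beta_kS[W_k]+B_k[W]+(\mu Y)_k$ and the $\alpha_k,\mu_m$ are unknown real constants.

The second equation says $|O_k|=\pi$. If also $\mu=0$, the first says that the boundary of each patch $z_k+\varepsilon_kO_k$, of vorticity $2\beta_k$, moves with the fluid. We then have an Euler solution. Call $\lambda$ **good** if (4) has a solution with $\mu=0$ and $\|W-e^{i\theta}\|_1\le C\varepsilon^2$.

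We record three facts.

**Stream function.** We have $U_k=i\nabla\psi_k(W_k)$, where
$$\psi_k(y)=\frac{\beta_k}\pi\int_{O_k}\log|y-y'|\,dy'+\varepsilon_k^{-2}\Psi^W_k(z_k+\varepsilon_ky)-\varepsilon_k^{-1}\nabla\Psi_k(z_k)\cdot y-(\mu Y)_k\wedge y .$$
Hence, omitting the index $k$,
$$\mathcal F\wedge W_\theta=W_t\wedge W_\theta+\partial_\theta(\psi\circ W),\qquad \dot{\mathfrak a}=2\int_{\mathbb T}\mathcal F\wedge W_\theta\,d\theta.\tag{5}$$

**The map $S$.** Put $[w]=\dfrac{w(\theta)-w(\theta')}{e^{i\theta}-e^{i\theta'}}$. Expanding each mode gives $\|[w]\|_\sigma\le C\|w\|_{\sigma,1}$. For $W=e^{i\theta}+w$, the quotient in $S$ equals $-e^{i(\theta+\theta')}(1+[w])/(1+\overline{[w]})$. So $S$ is bounded and analytic from a small $\|\cdot\|_{\sigma,1}$-ball to $X_\sigma$, uniformly in $\sigma$.

Also $S[\zeta+AW]=AS[W]$ for complex constants $\zeta$ and $A\neq0$. Expanding the quotient gives
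$$S[e^{i\theta}+w]=ie^{i\theta}+w_\theta-\mathcal Tw+\mathcal N(w),$$
where $\mathcal N$ vanishes to second order and
$$(\mathcal Tw)_n=\begin{cases}i(n-1)w_n,&n\ge1,\\ inw_n+i\,\overline{w_{2-n}},&n\le0,\end{cases}\qquad\quad \mathcal N(qe^{-i\theta})=-i|q|^2e^{i\theta}.\tag{6}$$
On the modes $n\ne0,1$, the operator $\mathcal T$ is triangular, and its inverse gains one derivative.

**The map $B$.** Expand $G_{kl}$ in power series and use
$$\int_Of=2\pi\int_0^1\!\!\int_{\mathbb T}f(\varrho W)\,\varrho\,W\wedge W_\theta\,d\theta\,d\varrho.$$
This shows that $B$ is bounded and analytic in $(\varepsilon,W)$ between the same spaces, including at $\varepsilon=0$. By the mean value property, $\Psi^W=\Psi$ when $W=e^{i\theta}$. Therefore, with $w=W-e^{i\theta}$,
$$B_k[W]=i\varpi W_k+\sum_{n\ge1}\varepsilon^{n-1}\overline{s_{k,n}W_k^n}+B_k^\circ+O(\varepsilon\|w\|_{\sigma,1}),\tag{7}$$
where $B_k^\circ=O(\|w\|_{\sigma,1})$ is independent of $\theta$.

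## 3. An exponentially accurate approximate solution

**Lemma 4.** *There are $c_0>0$ and $(W^0,\alpha^0,\mu^0)$, holomorphic in $t$ and $\lambda$ in fixed complex neighbourhoods of $\mathbb T$ and $\Lambda$, with $\mathfrak a=0$ and $\|\mathcal F\|_6\le e^{-c_0/\varepsilon^2}$ there. On these neighbourhoods,*
$$W_k^0=\zeta_k(t)+A_k(t)\,(e^{i\theta}+\varepsilon^2v_k),\qquad \zeta,\ A-1,\ \mu^0=O(\varepsilon^2),$$
$$v_k=\sum_{n=1}^3v_{k,-n}e^{-in\theta}+O(\varepsilon^3),\qquad v_{k,-n}=O(\varepsilon^{n-1}),\qquad v_{k,-1}=\frac{i\bar s_k}{b_k}+O(\varepsilon^2),\tag{8}$$
$$\alpha_k^0=\beta_k+\varpi-\frac{2\langle|s_k|^2\rangle}{\beta_k}+O(\varepsilon^3).\tag{9}$$
*The remainder in $v_k$ is measured in $\|\cdot\|_{6,1}$.*

*Proof.* Take $W$ of the stated form, where $v$ has no modes $0,1$ and
$$A=e^{i\phi(t)}\Big(1+\varepsilon^4\sum_nn|v_n|^2\Big)^{-1/2},\qquad \phi\text{ real}.$$
Then $\mathfrak a=0$. With $\nu=\alpha-\beta$,
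$$\begin{aligned}A^{-1}\mathcal F={}&A^{-1}(\dot\zeta-B-\mu Y)+\frac{\dot A}A(e^{i\theta}+\varepsilon^2v)+\varepsilon^2\dot v\\&+\nu(ie^{i\theta}+\varepsilon^2v_\theta)+b\,\mathcal Tv-\beta\mathcal N(\varepsilon^2v).\end{aligned}\tag{10}$$

*A regular problem.* Modify (10) in three ways:

- replace $\varepsilon^2\dot v$, also inside $\dot A$, by an independent function $\mathsf y$;
- discard the real part of mode $1$;
- append the quantities $\langle\phi\rangle$ and $\mathcal C(\zeta)$.

This defines a map $\mathcal G(\varepsilon,\mathsf x,\mathsf y)$, where $\mathsf x=(\zeta,\phi,v,\nu,\mu)$. We use bounded holomorphic functions on $|\operatorname{Im}t|<\rho$. The norms are $C^1$ for $\zeta$ and $\phi$, $\|\cdot\|_{6,1}$ for $v$, and $\|\cdot\|_6$ for $\mathsf y$ and the values. The map $\mathcal G$ is analytic up to $\varepsilon=0$, uniformly in $\rho\le\rho_0$.

At $\varepsilon=0$ and $\mathsf y=0$, expression (10) becomes
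$$e^{-i\phi}(\dot\zeta-M\zeta-\mu Y)+i(\dot\phi+\nu-\varpi)e^{i\theta}+b\,\mathcal Tv-\bar se^{-2i\phi}e^{-i\theta}.$$
It vanishes at $\zeta=\phi=\mu=0$, $\nu=\varpi$, $v=i\bar se^{-i\theta}/b$. The derivative in $\mathsf x$ there is invertible. Indeed, mode $1$ determines $(\phi,\nu)$, the modes $n\neq0,1$ then determine $v$, and mode $0$ determines $(\zeta,\mu)$ by Lemma 3.

The implicit function theorem gives a zero $\mathsf x=\Xi(\mathsf y)$ for small $\varepsilon$ and $\mathsf y$. It is holomorphic in $\lambda$, Lipschitz in $\mathsf y$ uniformly in $\rho$, and compatible with restriction to smaller strips.

*Iteration.* Set $\mathsf y_0=0$ and $\mathsf y_{n+1}=\varepsilon^2\partial_tv(\Xi(\mathsf y_n))$. Write $|\cdot|_\rho$ for the norm on the strip of width $\rho$. Cauchy's estimate gives $|\mathsf y_1|_{\rho_0/2}\le C\varepsilon^2$ and
$$|\mathsf y_{n+1}-\mathsf y_n|_{\rho-\delta}\le C\varepsilon^2\delta^{-1}|\mathsf y_n-\mathsf y_{n-1}|_\rho .$$
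Take $\delta=2C\varepsilon^2$ and stop at $n=\lfloor\rho_0/4\delta\rfloor$. On the strip of width $\rho_0/4$ we have $\mathsf y_n=O(\varepsilon^2)$ and $\mathsf y_{n+1}-\mathsf y_n=O(2^{-n})$.

For $\mathsf x=\Xi(\mathsf y_n)$ it follows that $A^{-1}\mathcal F=f(t)e^{i\theta}+O(2^{-n})$, where $f$ is the discarded component. By (5) and $\mathfrak a=0$, also $f=O(2^{-n})$. This proves the bound on $\mathcal F$.

*Expansions.* Let $\tilde{\mathsf x}$ be given by $\zeta=\phi=\mu=0$, $\nu=\varpi$ and
$$v_k=\frac i{b_k}\Big(\bar s_{k,1}e^{-i\theta}+\frac\varepsilon2\bar s_{k,2}e^{-2i\theta}\Big).$$
By (7), $\mathcal G(\varepsilon,\tilde{\mathsf x},\mathsf y_n)=O(\varepsilon^2)$. Hence $\mathsf x=\tilde{\mathsf x}+O(\varepsilon^2)$.

In particular $\varepsilon^2v=qe^{-i\theta}+O(\varepsilon^3)$ with $q=i\bar s/\beta$, and (6) gives $\beta\mathcal N(\varepsilon^2v)=-i\beta|q|^2e^{i\theta}+O(\varepsilon^3)$. Shrink the time strip once more. Modulo $O(\varepsilon^3)$, every term on the right of (10) other than $b\mathcal Tv$ now lies in the modes $-3,\dots,1$. Inverting $\mathcal T$ gives (8).

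The imaginary part of mode $1$ reads
$$\dot\phi+\nu+\beta|q|^2=\varpi+\operatorname{Im}(\bar s\bar q)+O(\varepsilon^3).$$
Averaging in time gives (9). ∎

## 4. The linearized operator

Let $E=\mathcal F(W,\alpha,\mu)$, and let $D\mathcal F[h,\hat\mu]$ be the derivative in $(W,\mu)$. Since $\psi$ depends on the domains and not on their parametrizations, every real function $\tau$ satisfies
$$D\mathcal F[\tau W_\theta,0]=(\tau_t+\alpha\tau_\theta)W_\theta+\tau E_\theta.\tag{11}$$

For a general $h$ put $\eta=h\wedge W_\theta$, and let $\delta\psi$ be the variation of $\psi$. Differentiate the first identity in (5), using $\nabla\psi\cdot h=-U\wedge h$:
$$D\mathcal F[h,\hat\mu]\wedge W_\theta+E\wedge h_\theta=\eta_t+\partial_\theta\big((W_t-U)\wedge h+\delta\psi\circ W\big).$$
Since $W_t-U=E-\alpha W_\theta$, this gives
$$D\mathcal F[h,\hat\mu]\wedge W_\theta=\mathcal L(\eta,\hat\mu)+E_\theta\wedge h,\qquad \mathcal L(\eta,\hat\mu):=\eta_t+\alpha\eta_\theta+\partial_\theta(\delta\psi\circ W).\tag{12}$$
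The transport part of $\mathcal L$ thus has constant coefficients.

If $\eta$ has zero mean in $\theta$, then
$$\delta\psi_k\circ W_k=-\beta_k|\partial_\theta|^{-1}\eta_k+\sum_l\frac{2\kappa_l}{\varepsilon_k^2}\int_{\mathbb T}\Gamma_{kl}\,\eta_l(\theta')\,d\theta'-(\hat\mu Y)_k\wedge W_k,$$
$$\Gamma_{kl}=G_{kl}\big(z_k+\varepsilon_kW_k(\theta),\,z_l+\varepsilon_lW_l(\theta')\big)+\delta_{kl}\log\big|[W_k]\big| .$$
For general $\eta$, subtract $G_{kl}(z_k+\varepsilon_kW_k(\theta),z_l)$ from $\Gamma_{kl}$ and let $|\partial_\theta|^{-1}$ vanish on constants.

We now symmetrize $\mathcal L$ on functions of zero mean. Put
$$\varsigma_k=\operatorname{sgn}\kappa_k,\qquad p_k=|\kappa_k|^{1/2}r_k,\qquad \mathsf u_k=p_k\eta_k,\qquad g_{m,k}=-\varsigma_kp_kY_{m,k}\wedge W_k,$$
and define
$$\mathcal A(\mathsf u,\hat\mu)=\Big(\big(\varsigma_kp_k\partial_\theta^{-1}\mathcal L_k(\eta,\hat\mu)\big)_k,\ \big((g_m,\mathsf u)_{L^2}\big)_m\Big).$$
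Then $\mathcal A=\mathcal D+\mathcal K$, where:

- $\mathcal D$ multiplies $e^{i(\ell t+j\theta)}$ in component $k$ by $\varsigma_k(\ell/j+\alpha_k-\beta_k/|j|)$, and is zero on $\hat\mu$.
- $\mathcal K$ consists of the integral operator with kernel $2\varsigma_k\varsigma_l|\beta_k\beta_l|^{1/2}\Gamma_{kl}$, the map $\hat\mu\mapsto\sum\hat\mu_mg_m$, and the adjoint of that map. Zero modes are removed.

The kernel is real and symmetric, so $\mathcal A$ is symmetric in $L^2$. The kernel and the $g_m$ have $\sigma$-norm $O(\varepsilon^{-2})$, and they depend analytically on $W$ in the norm $\|\cdot\|_{\sigma,1}$.

Let $\Pi_1$ project onto the modes $|j|=1$ together with $\hat\mu$. Let $\Pi_2$ project onto $|j|=2$, and $\Pi_3$ onto $|j|\ge3$.

**Lemma 5.** *At $(W^0,\alpha^0)$ the following hold, also for complex $\lambda$ near $\Lambda$.*

*(i) $\Pi_n\mathcal K\Pi_{n'}=O(\varepsilon^{\min(n+n'-2,\,3)})$. The bound holds for the kernels and for their time derivatives.*

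*(ii) $\mathcal A_{11}=\Pi_1\mathcal A\Pi_1$ has a uniformly bounded inverse from $H^{s}_t$ to $H^{s+1}_t$, for $s=-1,0$.*

*Proof.* (i) Since $W^0=e^{i\theta}+O(\varepsilon^2)$, we have $\Pi_n(\varepsilon^{j-1}W_k^j)=O(\varepsilon^{n-1})$ for $j\ge1$. This handles the $g_m$.

The function $G_{kl}$ is harmonic in each variable. Up to functions of one angle, its contribution is therefore a geometrically convergent series in the products $\varepsilon^{j-1}W_k(\theta)^j\,\varepsilon^{j'-1}W_l(\theta')^{j'}$ with $j,j'\ge1$, where either factor may be conjugated. It satisfies the bound.

For the logarithm, (8) gives
$$\begin{aligned}\varepsilon^{-2}\log\big|1+\varepsilon^2[v]\big|=-\operatorname{Re}\Big(&\sum_{\substack{j,j'\ge1\\ j+j'\le4}}v_{1-j-j'}\,e^{-i(j\theta+j'\theta')}\\&+\frac{\varepsilon^2}2v_{-1}^2e^{-2i(\theta+\theta')}\Big)+O(\varepsilon^3).\end{aligned}\tag{13}$$
This also satisfies the bound. Time derivatives are controlled by Cauchy's estimate.

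(ii) Write $\eta_k=\zeta_k(t)\cdot e^{i\theta}$, so that $\int_{\mathbb T}e^{i\theta}\eta_k=\zeta_k/2$. Up to errors $O(\varepsilon)$ involving no time derivative, the contributions to $\Pi_1\mathcal L$ are as follows. The constant-coefficient part gives $(\dot\zeta_k-i\varpi\zeta_k)\cdot e^{i\theta}$. Formula (13) gives $-(\bar s_k\bar\zeta_k)\cdot e^{i\theta}$. The bilinear term of $G_{kl}$ gives the last term of (3), with a minus sign. Thus
$$\Pi_1\mathcal L=(\dot\zeta-M\zeta-\hat\mu Y)\cdot e^{i\theta}+O(\varepsilon),\qquad (g_m,\mathsf u)=-\tfrac12\mathcal C_m(\zeta)+O(\varepsilon^2)$$
as operators, and Lemma 3 applies. ∎

Let $\mathcal A_J$ be the compression of $\mathcal A(W^0,\alpha^0)$ to $\hat\mu$ and the modes $1\le|j|\le J$, with no truncation in time. With $\Pi'$ the projection onto $2\le|j|\le J$, its Schur complement is
$$\mathcal S=\mathcal D\Pi'+\mathcal R,\qquad \mathcal R=\Pi'\mathcal K\Pi'-\Pi'\mathcal K\Pi_1\mathcal A_{11}^{-1}\Pi_1\mathcal K\Pi'.\tag{14}$$
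By Lemma 5, in $L^2$ operator norm,
$$\|\mathcal R\|\le C\varepsilon^2,\qquad\|\Pi_3\mathcal R\|\le C\varepsilon^3,\qquad\|\mathcal A_J^{-1}\|\le C(1+\|\mathcal S^{-1}\|).\tag{15}$$

## 5. The Newton scheme

**Proposition 6.** *There is $c_1>0$ with the following property. Let $J$ be an integer with $(\log\varepsilon)^2\le J\le c_1\varepsilon^{-2}$, and put $\gamma=e^{-J}$. Let $I\subset\Lambda$ be an interval on which, for all $k$,*
$$|\partial_\lambda\alpha_k^0|\ge\gamma^{1/4},\qquad|\partial_\lambda\beta_k|\le\tfrac32|\partial_\lambda\alpha_k^0|.\tag{16}$$
*Let $I_0=\{\lambda\in I:\|\mathcal A_J^{-1}\|\le\gamma^{-1}\}$. Then every $\lambda\in I_0$ outside a set of measure at most $\gamma^{1/2}$ is good.*

*Proof.* Fixed powers of $J$ and $\varepsilon^{-1}$ are $\gamma^{-o(1)}$. For a function of $\lambda$ on a subset of $I_0$, a starred norm denotes the supremum plus the Lipschitz constant.

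In Steps 1 and 2, let $1\le\sigma-\delta<\sigma\le2$. We assume that $W$ is $C^1$ in time and that, on the parameter set considered,
$$\|W-W^0\|^*_{\sigma,1}+|\alpha-\alpha^0|^*+|\mu-\mu^0|^*\le\gamma^6,\tag{17}$$
$$\operatorname{dist}(j\alpha_k-\iota\beta_k,\mathbb Z)\ge\gamma j^{-3}\qquad(\iota\in\{0,1\},\ j\ge1+\iota).\tag{18}$$

**Step 1: inverting $\mathcal A=\mathcal A(W,\alpha)$.** Let $\mathcal B$ be the direct sum of $\mathcal A_J$ and the restriction of $\mathcal D(\alpha)$ to $|j|>J$.

For real $x$, the inverse of $\partial_t+ix$ on $C(\mathbb T)$ has norm at most $C/\operatorname{dist}(x,\mathbb Z)$. So $\mathcal B^{-1}$ has norm at most $C\gamma^{-1}j^4$ on a mode $|j|>J$. On the low modes, the equation $\mathcal A_J(\mathsf u,\hat\mu)=f$ bounds $\partial_t\mathsf u$ in $L^2$ by $CJ\varepsilon^{-2}\gamma^{-1}\|f\|_{L^2}$. Consequently
$$\|\mathcal B^{-1}\|_{X_\sigma\to X_0}\le\gamma^{-2},\qquad\|\mathcal B^{-1}\|_{X_\sigma\to X_{\sigma-\delta}}\le(\gamma\delta)^{-C}.$$

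The difference $\mathcal E=\mathcal A-\mathcal B$ has three parts: the change of $\alpha$ on $|j|\le J$, the operator $\mathcal K(W)-\mathcal K(W^0)$, and the part of $\mathcal K(W^0)$ involving a mode above $J$. Since $W^0$ is bounded in $\|\cdot\|_{6,1}$,
$$\|\mathcal E\|_{X_0\to X_\sigma}\le e^{2J}\gamma^6+C\varepsilon^{-2}\gamma^6+C\varepsilon^{-2}e^{-4J}\le\gamma^3.$$
Hence $\mathcal A^{-1}=\mathcal B^{-1}(1+\mathcal E\mathcal B^{-1})^{-1}$ exists.

The coefficient of $\partial_t$ in $\mathcal B$ is independent of $\lambda$. The resolvent identity therefore gives Lipschitz bounds, polynomial in $\gamma^{-1}$ and $j$, for the inverse of each block of $\mathcal B$ and for $(1+\mathcal E\mathcal B^{-1})^{-1}$. We obtain
$$\|\mathcal A^{-1}f\|^*_{\sigma-\delta}\le(\gamma\delta)^{-C}\|f\|^*_\sigma.\tag{19}$$

**Step 2: one correction.** Let $\mathsf e=\|E\|^*_\sigma+\|\mathfrak a\|_0^*$. First solve
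$$\mathcal L(\eta,\hat\mu)=-E\wedge W_\theta,\qquad\int_{\mathbb T}\eta\,d\theta=-\mathfrak a/2.$$
By (5), the mean of the first equation follows from the second. The remaining part is solved by (19), with the normalization $(g_m,\mathsf u)=0$.

Put $\mathbf n=-iW_\theta/|W_\theta|^2$, so that $\mathbf n\wedge W_\theta=1$, and let $R=E+D\mathcal F[\eta\mathbf n,\hat\mu]$. By (12),
$$R=(\mathbf n\wedge R)W_\theta+(E_\theta\wedge\eta\mathbf n)\,\mathbf n.$$
By (18) with $\iota=0$, there are a unique constant $\hat\alpha$ and a unique $\tau$ of zero space-time mean such that
$$\tau_t+\alpha\tau_\theta+\hat\alpha=-\mathbf n\wedge R.$$

Set $h=\eta\mathbf n+\tau W_\theta$. By (11), the errors at $(W+h,\alpha+\hat\alpha,\mu+\hat\mu)$ are
$$E^+=(E_\theta\wedge\eta\mathbf n)\mathbf n+\tau E_\theta+\hat\alpha h_\theta-\big(U[W+h]-U[W]-D_WU\,h\big),\qquad \mathfrak a^+=\int_{\mathbb T}h\wedge h_\theta\,d\theta.$$
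Every term is quadratic.

The only time derivative in $\mathbf n\wedge R$ occurs in $\eta\,\mathbf n\wedge\mathbf n_t$, and it is controlled by $W_t=E-\alpha W_\theta+U$. Divide the loss $\delta$ among the finitely many inversions and $\theta$-derivatives. Then (19) and Cauchy's estimates give
$$\|h\|^*_{\sigma-\delta,1}+|\hat\alpha|^*+|\hat\mu|^*\le(\gamma\delta)^{-C}\mathsf e,\qquad \mathsf e^+\le(\gamma\delta)^{-C}\mathsf e^2,\tag{20}$$
provided $(\gamma\delta)^{-C}\mathsf e\le\gamma^7$. Here $\mathsf e^+$ is measured at width $\sigma-\delta$, and $C$ does not depend on $c_1$. The equations for $\eta$ and $\tau$ show that $h$ is $C^1$ in time.

**Step 3: iteration.** Start from Lemma 4, with $\sigma_n=1+2^{-n}$ and $\delta_n=2^{-n-1}$. Given $(W^n,\alpha^n,\mu^n)$ on $I_n$, let $I_{n+1}\subset I_n$ be the set where $\alpha^n$ satisfies (18), with $2\gamma$ in place of $\gamma$, for all $j>n$. Apply Step 2 on $I_{n+1}$.

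By (20), the numbers $\vartheta_n=(2/\gamma\delta_n)^C\mathsf e_n$ satisfy $\vartheta_{n+1}\le\vartheta_n^2$. Since $\mathsf e_0\le Ce^{-c_0/\varepsilon^2}$, we have $\vartheta_0\le\gamma^7$ if $c_1$ is small. So the $n$th correction is at most $\gamma^{7\cdot2^n}$, and (17) persists.

Condition (18) for $j\le n$ is inherited from step $j-1$, because
$$|\alpha^n-\alpha^{j-1}|\le2\gamma^{7\cdot2^{j-1}}\le\gamma j^{-4}.$$
This closes the induction. On $\bigcap I_n$ the iterates converge in $\|\cdot\|_{1,1}$, and their time derivatives converge by the equation. The limit solves (4).

**Step 4: measure.** By (16) and (17), the function $f=j\alpha_k^n-\iota\beta_k$ satisfies
$$|f(\lambda)-f(\lambda')|\ge\tfrac j8\gamma^{1/4}|\lambda-\lambda'|\quad\text{on } I_n,$$
and $|f|\le Cj\varepsilon^{-2}$. Each condition therefore removes measure at most $C\varepsilon^{-2}\gamma^{3/4}j^{-3}$. The sum over $n\ge0$ and $j>n$ is at most $\gamma^{1/2}$.

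**Step 5: $\mu=0$.** The $k$th patch moves with the Euler velocity in the chosen frame, plus the uniform velocity $\varepsilon\sum_m\mu_m\nabla_kH_m(z(t))$.

Each $H_n$ has a counterpart $\mathcal H_n$ whose derivative along the Euler velocity vanishes. It is
$$\frac1{2\pi}\int\chi\,\omega+\frac1{8\pi^2}\iint G\,\omega\,\omega\qquad\text{or}\qquad\frac1{2\pi}\int\chi'\omega .$$
The logarithmic self-energy of a patch is invariant under translation. So the gradient of $\mathcal H_n$ with respect to translating patch $k$ is $\nabla_kH_n(z(t))+O(\varepsilon)$. By periodicity,
$$0=\Big\langle\frac{d\mathcal H_n}{dt}\Big\rangle=\varepsilon\sum_m\big(\langle\nabla H_n\cdot\nabla H_m\rangle+O(\varepsilon)\big)\mu_m.$$
The Gram matrix is invertible, so $\mu=0$. ∎

## 6. Proof of Theorem 2

**Proposition 7.** *Suppose that the derivatives $\partial_\lambda|b_k|$ are all positive on $\Lambda$, or all negative. Then every $\lambda\in\Lambda$ outside a set of measure at most $e^{-c/\varepsilon^2}$ is good.*

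*Proof.* Take $J=\lfloor c_1\varepsilon^{-2}\rfloor$ and $I=\Lambda$. Condition (16) follows from (9) and Cauchy's estimate. Similarly, (15) gives
$$\partial_\lambda\mathcal S=\varepsilon^{-2}\operatorname{diag}\big((1-|j|^{-1})\,\partial_\lambda|b_k|\big)+O(1),\qquad 2\le|j|\le J.$$
This operator is definite, whatever the signs of the circulations.

The family $\mathcal S(\lambda)$ is self-adjoint and holomorphic, with fixed domain $H_t^1$ and compact resolvent. By Rellich's theorem [K, Theorem VII.3.9], its eigenvalues and an orthonormal eigenbasis can be chosen analytic on $\Lambda$. Each eigenvalue is then monotone, with speed comparable to $\varepsilon^{-2}$.

A branch that meets $[-1,1]$ is thus $O(\varepsilon^{-2})$ on all of $\Lambda$. Since $\mathcal S=\operatorname{diag}(\varsigma_k\ell/j)+O(\varepsilon^{-2})$, there are at most $CJ^2\varepsilon^{-2}$ such branches. Each lies in $[-\gamma^{1/2},\gamma^{1/2}]$ on a set of measure at most $C\varepsilon^2\gamma^{1/2}$. By (15), $|\Lambda\setminus I_0|\le CJ^2\gamma^{1/2}$. Proposition 6 completes the proof. ∎

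To prove Theorem 2, keep the orbit fixed and use the radii $\lambda r_k$, with $\lambda\in[\frac12,1]$. Apply Proposition 7 with $\varepsilon=2^{-n}$. The excluded core sizes in $[2^{-n-1},2^{-n}]$ have measure at most $2^{-n}e^{-c4^n}$. Summing over $n$ proves the theorem. ∎

## 7. Love's orbits and Theorem 1(b)

By scaling, take $y_0=1$. We work with two vortices in the upper half-plane, where $G=\log|x-y|-\log|x-\bar y|$. Odd reflection gives planar solutions.

Write $z_1-z_2=x+i\xi$, $P=(1+x^2)^{-1}$ and $Q=(1-\xi^2)^{-1}$. In the fixed frame and the original time, (2) gives $\operatorname{Im}(z_1+z_2)=1$ and
$$Q-P=(x^2+\xi^2)PQ=\lambda:=\frac{\xi_0^2}{1-\xi_0^2}\in(0,1),$$
$$\dot x=-\xi Q^2/\lambda,\qquad\dot\xi=xP^2/\lambda,\qquad\frac d{dt}\operatorname{Re}(z_1+z_2)=P+Q.$$
Put $x\sqrt P=\sqrt\lambda\cos\varphi$ and $\xi\sqrt Q=\sqrt\lambda\sin\varphi$. Then
$$P=1-\lambda\cos^2\varphi,\qquad Q=1+\lambda\sin^2\varphi,\qquad\dot\varphi=(PQ)^{3/2}/\lambda.$$
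Hence
$$T=\lambda\int_0^{2\pi}\frac{d\varphi}{(PQ)^{3/2}},\qquad L=\frac\lambda2\int_0^{2\pi}\frac{(P+Q)\,d\varphi}{(PQ)^{3/2}}.$$

**Lemma 8.** *For every $\lambda\in(0,1)$ we have $T'>0$ and $(L^2/T)'>0$, and the orbit is nondegenerate in the frame moving with speed $L/T$.*

*Proof.* Let $K$ be the complete elliptic integral of the first kind, as a function of the modulus. Rescaling $\tan\varphi$ gives
$$\int_0^{2\pi}\frac{d\varphi}{\sqrt{(P+u)(Q+w)}}=\frac{4K(\mathsf k)}{\sqrt{(1+u)(1+w)}},\qquad\mathsf k^2=\frac{\lambda(\lambda+w-u)}{(1+u)(1+w)}.$$
Applying $\partial_w\mp\partial_u$ at $u=w=0$ yields $T=8K'(\lambda)$ and $L=4\lambda\,(\lambda K(\lambda))'$, where primes denote derivatives.

Now $K=\frac\pi2\sum k_n\lambda^{2n}$, with $k_0=1$ and $k_{n+1}=k_n\big(\frac{2n+1}{2n+2}\big)^2$. So
$$L=2\pi\sum_{n\ge0}(2n+1)k_n\lambda^{2n+1},\qquad T=2\pi\sum_{n\ge0}\frac{2n+1}{n+1}\,(2n+1)k_n\lambda^{2n+1}.$$
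Thus $L\le T$ and $0<T'<2L'$. This gives $2TL'-LT'>0$.

The scaled orbits $\varrho z(t/\varrho^2)$ have period $\varrho^2T$ and drift $\varrho L$. We have just shown that $(\varrho,\lambda)\mapsto(\varrho^2T,\varrho L)$ is a local diffeomorphism. Let $\mathsf M$ be the monodromy matrix and $\mathbf 1=(1,1)$. Differentiating $z(T)=z(0)+L\mathbf 1$ within this family gives
$$(\mathsf M-1)\,\delta z(0)=\delta L\,\mathbf 1-\delta T\,\dot z(0).\tag{21}$$
So the real $4\times4$ matrix $\mathsf M-1$ has rank at least two. Its kernel is therefore spanned by the independent vectors $\mathbf 1$ and $\dot z(0)$. ∎

After normalizing the period, $\kappa_1=\kappa_2=\kappa(\lambda):=T/4\pi$ and $\varpi=0$. In the moving frame, $z_2(t)=z_1(t+\pi)$.

If $r_1=r_2$, the involution $(k,t)\mapsto(3-k,t+\pi)$ preserves all the equations and normalizations of Sections 3 and 5. Each step there is uniquely determined by them. Hence the approximate and exact solutions satisfy $W_2(t)=W_1(t+\pi)$ and $\alpha_1=\alpha_2$.

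Take $r_1=r_2=1$. Since $\kappa'>0$, Proposition 7 applies. Returning to the original time gives vorticity $\varepsilon^{-2}$ and proves Theorem 1(b). ∎

## 8. Proof of Theorem 1(a)

Now take $r_1=r_2=\sqrt{\kappa(\lambda)}$, so that $\beta=\varepsilon^{-2}$ is independent of $\lambda$. Choose $\Lambda\subset(0,1)$ whose interior contains the parameters corresponding to $[\xi_*,\xi^*]$.

**Proposition 9.** *For all small $\varepsilon$ and each such parameter $\lambda_0$, there is a good $\lambda$ with $|\lambda-\lambda_0|\le\exp(-\varepsilon^{-c})$.*

*Proof.* **Step 1: three nonconstant functions.** By (9), $\alpha^0=\beta-\varepsilon^2a(\lambda)+O(\varepsilon^3)$, where
$$a=2\kappa^2\Big\langle\big|(z_1-z_2)^{-2}-(z_1-\bar z_1)^{-2}-(z_1-\bar z_2)^{-2}\big|^2\Big\rangle .$$
At $t=0$ the expression inside the modulus is $-\xi_0^{-2}+(1+\xi_0)^{-2}+1<0$. So $a>0$. Define also
$$a_\pm=a-\tfrac32\kappa^2\big\langle(z_1-\bar z_1)^{-4}\pm(z_1-\bar z_2)^{-4}\big\rangle .$$
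These are real by the half-period symmetry.

The analytic functions $a,a_+,a_-$ are nonconstant on $(0,1)$. To see this, use
$$|z_1-z_2|^{-2}=PQ/\lambda,\qquad|z_1-\bar z_2|^{-2}=P,\qquad z_1-\bar z_1=i(1+\xi).$$
As $\lambda\to0$ we have $\kappa\sim\lambda/2$, so all three stay bounded. As $\lambda\to1$ we have $\kappa\to\infty$, and the integrands stay bounded. The measure $dt/T$ concentrates at $\varphi=0,\pi$, where $P\to0$ and $\xi=0$. Hence $a/\kappa^2\to2$ and $a_\pm/\kappa^2\to\frac12$, so all three tend to infinity.

Consider the functions
$$F_0=-a'\prod_{i=1}^n\frac{t_i-f_i}{1+|t_i|},\qquad0\le n\le8,\quad f_i\in\{a,a_+,a_-\},\quad t_i\in[-\infty,\infty],\tag{22}$$
where a factor equals $\pm1$ if $t_i=\pm\infty$. They form a compact family of analytic functions, and none vanishes identically. So there are an integer $m\ge1$ and $c_2>0$ such that
$$\max_{0\le q\le m}|F_0^{(q)}(\lambda)|\ge c_2\qquad\text{for all such }F_0\text{ and all }\lambda\in\Lambda.\tag{23}$$
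Set $J=\lfloor\varepsilon^{-1/(4m+4)}\rfloor$ and $\gamma=e^{-J}$.

**Step 2: few resonances.** The eigenvalues of $\mathcal D$ are
$$d_{\ell j}=\frac\ell j+\alpha^0-\frac\beta{|j|}=\varepsilon^2\big(t_{\ell j}-a(\lambda)\big)+O(\varepsilon^3),$$
where $t_{\ell j}$ is real and independent of $\lambda$. Call $(\ell,j)$ *resonant* in either of two cases:

- $|j|=2$ and $|d_{\ell j}(\lambda_0)|\le\varepsilon$;
- $3\le|j|\le J$ and $|d_{\ell j}(\lambda_0)|\le\varepsilon^2J^{-3}$.

For each $j$ at most one $\ell$ is resonant, and it satisfies
$$\ell=-(j-\operatorname{sgn}j)\,\varepsilon^{-2}+O(1).\tag{24}$$

Suppose that $(\ell,j)$ and $(\ell',j')$ are both resonant, with $3\le j<j'\le J$. We have the identity
$$(j'-1)j\,d_{\ell j}-(j-1)j'\,d_{\ell'j'}=\big[(j'-1)\ell-(j-1)\ell'\big]+(j'-j)(\alpha^0-\beta).$$
At $\lambda_0$ the left side has modulus at most $2\varepsilon^2/J$. The bracket is an integer. Since $a>0$, the last term has modulus between $c\varepsilon^2$ and $CJ\varepsilon^2<\frac12$. This is impossible.

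As $d_{-\ell,-j}=d_{\ell j}$, resonances occur only at $j=\pm2$ and at one other pair $\pm j$ at most. Counting both patches, the resonant space has dimension at most $8$.

**Step 3: reduction to a matrix.** On the complex disc $|\lambda-\lambda_0|\le J^{-4}$, each $d_{\ell j}$ varies by $O(\varepsilon^2J^{-4})$. So the nonresonant divisors keep half of their lower bounds. Let $\mathcal D_{\rm nr}^{-1}$ be the inverse of $\mathcal D$ on the nonresonant space, extended by zero. By (15),
$$\|\mathcal D_{\rm nr}^{-1}\mathcal R\|\le2\varepsilon^{-1}\|\mathcal R\|+2\varepsilon^{-2}J^3\|\Pi_3\mathcal R\|\le C\varepsilon J^3\ll1.$$
The nonresonant block of $\mathcal S$ is therefore invertible. The Schur complement on the resonant space is a holomorphic matrix
$$\mathcal M=(\mathcal D+\mathcal R)_{\rm res}+O(\varepsilon^3J^3).$$

We compute $\mathcal R_{\rm res}$ from (14). Let $\mathbf e$ be a resonant exponential. By (24), $|\ell|\ge c\varepsilon^{-2}$. Lemma 5(i) and one integration by parts in $t$ show that $\Pi_1\mathcal K\mathbf e$ is $O(\varepsilon^3)$ in $H^{-1}_t$. By Lemma 5, the second term of $\mathcal R$ then contributes $O(\varepsilon^4)$.

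The entries of the first term, $\Pi'\mathcal K\Pi'$, are of three kinds.

- If $j\ne j'$, then $|\ell-\ell'|\ge c\varepsilon^{-2}$ by (24). Integration by parts gives $O(\varepsilon^4)$.
- If $j=j'$ and $|j|\ge3$, the entry is $O(\varepsilon^3)$ by Lemma 5(i).
- If $j=j'=\pm2$, the entry is the time average of the coefficient of $e^{\pm2i(\theta-\theta')}$ in $2\beta\Gamma_{kl}$.

In the last case, both (13) and the term $\log|x-y|$ of $G$ contribute $O(\varepsilon^3)$, because their leading terms have frequencies of the same sign in $\theta$ and $\theta'$. The quartic term of the image part
$$-\log\big|z_k-\bar z_l+\varepsilon\sqrt\kappa\,(e^{i\theta}-e^{-i\theta'})\big|$$
contributes $\frac32\varepsilon^2\kappa^2\langle(z_k-\bar z_l)^{-4}\rangle$. By the half-period symmetry, this $2\times2$ matrix in $(k,l)$ is real and has eigenvectors $(1,\pm1)$.

In a basis independent of $\lambda$ we therefore have
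$$\varepsilon^{-2}\mathcal M=\operatorname{diag}\big(t_i-f_i(\lambda)\big)+O(\varepsilon J^3),\qquad f_i\in\{a,a_+,a_-\}.$$

**Step 4: a good interval.** Put
$$F=\varepsilon^{-2}\,\partial_\lambda\alpha^0\,\det\Big(\operatorname{diag}(1+|t_i|)^{-1}\,\varepsilon^{-2}\mathcal M\Big),$$
where the determinant is $1$ if there is no resonance. The matrix in this formula is bounded, and so is $\varepsilon^{-2}\partial_\lambda\alpha^0$. Cramer's rule, the Schur formula and (15) give
$$\|\mathcal A_J^{-1}\|\le\varepsilon^{-C}|F|^{-1},\qquad|\partial_\lambda\alpha^0|\ge c\varepsilon^2|F|.\tag{25}$$

On the disc, $F=F_0+O(\varepsilon J^3)$ with $F_0$ as in (22). Since $\varepsilon J^{4m+3}\le J^{-1}$, Cauchy's estimate and (23) give
$$\max_{q\le m}|F^{(q)}(\lambda_0)|\ge c_2/2.$$
On the disc of half the radius they also give $|F'|\le C$ and $|F^{(m+1)}|\le CJ^3$.

Let $h=\gamma^{1/(6m)}$. By Taylor's formula and the equivalence of norms on polynomials of degree at most $m$,
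$$\max_{[\lambda_0,\lambda_0+h]}|F|\ge ch^m-CJ^3h^{m+1}\ge\tfrac c2\gamma^{1/6}.$$
So $|F|\ge\gamma^{1/5}$ on an interval $I$ of length $\gamma^{1/5}$ lying within $2h$ of $\lambda_0$.

By (25) and $\partial_\lambda\beta=0$, condition (16) holds on $I$, and $I_0=I$. Since $|I|>\gamma^{1/2}$, Proposition 6 gives a good point in $I$. Finally, $2h\le\exp(-\varepsilon^{-c})$ for some $c>0$. ∎

**End of the proof of Theorem 1(a).** Given $\varepsilon$ and $\xi_0$, let $\lambda_0$ be the corresponding parameter. Apply Proposition 9 with $\varepsilon/\sqrt{\kappa(\lambda_0)}$ in place of $\varepsilon$. We obtain an Euler solution with vorticity $2\kappa(\lambda_0)\varepsilon^{-2}$, period $2\pi$ and drift $L(\lambda)$. Its patches have area $\pi\varepsilon^2\kappa(\lambda)/\kappa(\lambda_0)$.

Dilating space while keeping time and the values of the vorticity fixed is a symmetry of the Euler equation. Dilate by $L(\lambda_0)/L(\lambda)$, and then rescale time so that the period is $T(\lambda_0)$. The drift is now exactly $L(\lambda_0)$, and the vorticity is
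$$2\kappa(\lambda_0)\,\varepsilon^{-2}\cdot\frac{2\pi}{T(\lambda_0)}=\varepsilon^{-2}.$$

Because the period and drift equal those of the prescribed orbit, the domains $O_{t,k}=\varepsilon^{-1}(D_{t,k}-z_k(t;\lambda_0))$ satisfy both identities in (1). They differ from the domains bounded by $W_k$ by a dilation $1+O(|\lambda-\lambda_0|)$ and a translation $O(|\lambda-\lambda_0|/\varepsilon)$. So they are nearly circular and, after decreasing $c$, have the stated area. ∎

## 9. Further orbits covered by Theorem 2

**One vortex in a bounded domain.** By (21) with $L=0$, a periodic orbit with $dT/dH\ne0$ is nondegenerate. Proposition 7 also applies to families of such orbits. This gives the conclusion of [HHR, Theorem 1.1] without its spectral assumption and with an exponentially small exceptional set.

**Leapfrogging with unequal strengths.** Take two vortices in the half-plane with $\kappa_1+\kappa_2\ne0$, and fix the height of their centre of vorticity to be $1$. Then $H$ is $\kappa_1\kappa_2\log|z_1-z_2|$ plus an analytic function of $z_1-z_2$. Its level curves around $z_1=z_2$ give an analytic family of relative periodic orbits.

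As the pair tightens, $T\to0$ and $L/T\to(\kappa_1+\kappa_2)/2\neq0$. So $L^2/T$ is nonconstant. By (21), every orbit of the family outside the discrete set where $(L^2/T)'=0$ is nondegenerate.

**Three vortices in the plane.** Assume $\kappa_1+\kappa_2\ne0$ and $\kappa_1+\kappa_2+\kappa_3\ne0$. Put the centre of vorticity at $0$, fix the angular impulse, and reduce by rotations. The level curves of $H$ around $z_1=z_2$ again give an analytic family. Each orbit is periodic up to a rotation by an angle $\Theta$.

As the pair tightens, $T\to0$ and $\Theta/T$ has a nonzero limit. So $\Theta$ is nonconstant. Scaling changes $T$ and fixes $\Theta$. If $\Theta'\neq0$, the analogue of (21) shows that $\mathsf M-1$ has a two-dimensional kernel on the four-dimensional space of centred configurations. The centre of vorticity contributes the multipliers $e^{\pm i\Theta}$. So the orbit is nondegenerate whenever $\Theta'\ne0$ and $\Theta\notin2\pi\mathbb Z$, which excludes only a discrete set.
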